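\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\CC}{\mathcal C}

\begin{document}

\title{Strange attractors without SRB measures in the H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\{f_{a,b}\}$ be the real quadratic H\'enon family. We construct an arc of
parameters, and a subset of positive length in it, for which an iterate of $f_{a,b}$
has a strange attractor that carries no SRB measure. The attractor is the maximal
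invariant set of a trapping disc, it is a homoclinic class, and the derivative grows
exponentially along a dense orbit. Yet Lebesgue almost every point of the disc has
non-positive upper Lyapunov exponent. The proof combines a renormalization near two
homoclinic tangencies with a self-contained parameter exclusion that allows a neutral
fixed point.
\end{abstract}

\maketitle

\section{Introduction}

Benedicks and Carleson \cite{BC2} proved that the H\'enon maps
\[
f_{a,b}(x,y)=(x^2+a-by,\;x),\qquad b\ne0,
\]
have strange attractors for a set of parameters of positive measure near $(-2,0)$.
Mora and Viana \cite{MV} extended this to unfoldings of homoclinic tangencies.
Benedicks and Young \cite{BY} constructed SRB measures on the attractors of
\cite{BC2}, and the later constructions of Wang and Young \cite{WY} and Berger
\cite{Be1} also come with SRB measures. This leaves the following instance of the
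general existence problem surveyed in \cite{Y}:
\begin{itemize}
\item Must a strange attractor of a H\'enon map carry an SRB measure?
\end{itemize}

We use these terms as follows. A closed disc $R$ is \emph{trapping} for $F$ if
$F(R)\subset\operatorname{Int}R$. Its maximal invariant set
$\Lambda=\bigcap_{n\ge0}F^n(R)$ is a \emph{strange attractor} if it is the closure of
the unstable manifold of a hyperbolic saddle orbit, and if there are a point
$z\in\Lambda$ with dense forward orbit, a unit vector $v$ and $\chi>0$ such that
$|DF^n(z)v|\ge e^{\chi n}$ for all $n\geq0$. An \emph{SRB measure} is an invariant
probability measure with a positive Lyapunov exponent almost everywhere and with
absolutely continuous conditional measures on unstable manifolds.

Negative results are known in neighboring settings. Johnson \cite{J} found quadratic
interval maps with a transitive attractor and no absolutely continuous invariant
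probability; see also Hofbauer and Keller \cite{HK}. Hu and Young \cite{HY} showed that
a neutral fixed point can destroy the SRB measure of an otherwise Anosov diffeomorphism
of the torus. Their maps have no folds. Newhouse \cite{N} showed that dissipative
homoclinic classes with tangencies generically have no SRB measure, and Kiriki, Li and
Soma \cite{KLS} found such classes in the H\'enon family. In those two works the
unstable manifold meets the basin of a sink, so the class is not an attractor. To our
knowledge, no strange attractor without an SRB measure was known for a polynomial
diffeomorphism of the plane.

Our main result answers the question in the negative.

\begin{mtheorem}\label{A}
Every neighborhood of $(-2,0)$ contains a $C^1$ arc, disjoint from $\{b=0\}$, with the
following property. There are an integer $M\ge1$ and a subset of the arc of positive
length such that, for every $(a,b)$ in this subset, $F=f_{a,b}^M$ has a trapping disc
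$R$ whose maximal invariant set $\Lambda$ satisfies {\rm(i)--(iii)}.
\begin{enumerate}[\rm(i)]
\item $\Lambda$ is a strange attractor and a non-trivial homoclinic class.
\item $\Lambda$ contains a fixed point of $F$ with eigenvalue $-1$.
\item No SRB measure of $F$ is supported in $R$.
\end{enumerate}
\end{mtheorem}

Together with a theorem of Burguet \cite{Bu}, this shows that the exponential
instability of $\Lambda$ is not seen by typical orbits.

\begin{mcorollary}\label{B}
For the maps of Theorem \ref{A}, $F|\Lambda$ has positive topological entropy, while
$\limsup_n\frac1n\log\|DF^n(z)\|\le0$ for Lebesgue almost every $z\in R$.
\end{mcorollary}

We make no assertion about the time averages of these points. In particular, we do not
address the question on non-statistical H\'enon maps in \cite[Section 2.2]{X}.

The proof has two parts. In Section \ref{s:ren} we locate two independent homoclinic
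tangencies by perturbing from $b=0$, as is done for one tangency in \cite{KLS}, and we
renormalize along an orbit that passes through both folds. Rescalings through several
folds are used in \cite{GST,Be2}. Here we balance the two passage times so that the
limit is the quartic family $(x^2+\nu_1)^2+\gamma x+\nu_2$ with $\gamma\neq0$. Unlike a
composition of quadratic maps, such a map can have a neutral fixed point that repels on
both sides. One H\'enon parameter is spent on keeping this point neutral.

The other parameter is used to make the attractor transitive. The theorems of
\cite{MV,WY,Be1} do not allow a neutral point, so Sections
\ref{s:pre}--\ref{s:att} give a complete argument. Its outline (recovery after close
returns, exclusion of parameters, few critical points at each scale) is that of
\cite{BC1,BC2}, and the contracted directions of Lemma \ref{contr} come from
\cite{BC2}. We define critical points by the behavior of one tangent vector, in the
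spirit of \cite{PRH,CP}. There are two differences from \cite{BC2}. The induction runs
on the size of the derivative instead of on time, so it needs neither exponential
growth nor large deviation estimates. Also, a returning point is itself treated as an
approximate critical point, so no binding point has to be found. Once all unstable arcs
are known to grow, the mechanism of \cite{HY} excludes SRB measures.

\section{Preliminaries}\label{s:pre}

\subsection{A quartic map with a neutral fixed point}

For $A\in[0,1]$ put $Q(x)=x^4-Ax^3-x$. The derivative $Q'$ is at most $-1$ on
$(-\infty,3A/4]$ and increases afterwards. So $Q$ has exactly one real critical point
$c>0$, and $Q''(c)>0$. Put $c_j=Q^j(c)$. The positive fixed point $\beta$ solves
$\beta^3-A\beta^2=2$. Hence $5/4<\beta<2$ and $Q'(\beta)=\beta^3+5>7$.

For $A=0$ we have $-1/2<c_1<0$, so $c_2<1$. For $A=1$ we have $c=1$ and $c_2=3$.
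\emph{We fix $A\in(0,1)$ with $c_2=\beta$.} Since $Q<5/4$ on $[-2/3,0]$, we have
$c_1<-2/3$, and so $Q'(c_1)<-2$. Let $x^*\in(c,\beta)$ be the non-zero preimage of $0$.

\begin{lemma}\label{oneD}
All real periodic orbits of $Q$ other than $0$ are repelling, and $Q|[c_1,\beta]$ is
topologically conjugate to the full tent map. For every compact set
$Z\subset(c_1,\beta)\setminus\{0\}$, the numbers $|(Q^n)'(x)|$ with $n\geq0$ and
$Q^n(x)\in Z$ have a positive lower bound.
\end{lemma}

\begin{proof}
We have $Q^2(x)=x+2Ax^3+O(x^4)$. Thus $0$ is parabolic and repels along $\mathbb R$, so
its complex basin contains no real point. By Fatou's theorem \cite{Mi}, the basin of
every attracting or parabolic cycle contains a critical point. The orbit of $c$ lands
on the repelling point $\beta$. So the basin of $0$ contains one of the two non-real
critical points, and by symmetry both. Hence there is no other attracting or parabolic
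cycle, which proves the first claim. As $Q$ has no wandering intervals \cite{MS}, the
preimages of $c$ are dense in $[c_1,\beta]$, and the conjugacy follows.

The closure of the complex postcritical set meets $\mathbb R$ only in
$\{c_1,0,\beta\}$. So all inverse branches of all $Q^n$ are defined on discs of a fixed
radius about the points of $Z$. They are uniformly bounded, and Cauchy's estimate gives
the last claim.
\end{proof}

Put $u_0=-A/4$, $\gamma_*=-1+8u_0^3$ and
\begin{equation}\label{quartic}
P_{\nu,\gamma}(x)=(x^2+\nu_1)^2+\gamma x+\nu_2,\qquad \nu=(\nu_1,\nu_2).
\end{equation}
For $u=u_0+t$, let $\nu(t)$ be the parameter for which $u$ is a fixed point of
$P_{\nu,\gamma_*}$ with multiplier $-1$. Then $\nu_1(t)=-(1+\gamma_*)/(4u)-u^2$, so
$\nu_1(0)=-3u_0^2$, $\nu_1'(0)=0$ and $\nu_2'(0)=2$. Define
\[
Q_t(x)=P_{\nu(t),\gamma_*}(u+x)-u=x^4+4ux^3+(6u^2+2\nu_1(t))x^2-x .
\]
Then $Q_0=Q$, and $\dot Q:=\partial_tQ_t|_{t=0}$ equals $Q'+1$. Consequently
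\begin{equation}\label{T}
T:=\sum_{j\ge0}\frac{\dot Q(c_j)}{(Q^j)'(c_1)}
=2+\frac1{Q'(c_1)}\Bigl(1+\frac{Q'(\beta)+1}{Q'(\beta)-1}\Bigr)>2-\frac76>0 .
\end{equation}
Let $\beta_t$ be the continuation of $\beta$, and let $\beta_t^-$ be its preimage near
$c_1$. Implicit differentiation shows that the critical value of $Q_t$ is
$\beta_t^-+Tt+O(t^2)$. So for small $t>0$ the interval
$J_t=[\beta_t^-+Tt/2,\ \beta_t-Tt/2]$ is mapped into itself with a margin of at least
$Tt/3$. Put $R_t=J_t\times[-1,1]$.

Sections \ref{s:pre}--\ref{s:att} prove the following theorem.

\begin{theorem}\label{pert}
There are arbitrarily small $s>0$, and for each of them an $\eps>0$, with the following
property. Let $F_t$, $t\in I=[s,2s]$, be embeddings of $[c_1-1,\beta+1]\times[-2,2]$
into $\mathbb R^2$ such that $F_t(x,y)-(Q_t(x),0)$ has $C^6$ norm at most $\eps$ in
$(t,x,y)$. Suppose that the fixed point of each $F_t$ near the origin has an eigenvalue
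$-1$. Then, for a set of $t\in I$ of positive measure, $F_t$ and the trapping disc
$R_t$ satisfy {\rm(i)--(iii)} of Theorem \ref{A}.
\end{theorem}

\begin{convention}
Put $\alpha=10^{-3}$ and $\theta=10^{-5}$. The letter $K$ denotes large constants that
depend only on the family $Q_t$. Its value may change from line to line, and $O(\cdot)$
and $\asymp$ refer to such constants. We choose, in this order, a small $\rho>0$, a
large integer $m_1$, a large integer $m_0$, and a small $\eps$. We put
\[
\delta=\rho^{2m_1},\qquad s=\rho^{3m_0/2+1}.
\]
Constants written $K_\delta$ may depend on $\rho$ and $m_1$, but not on $m_0$ or
$\eps$. In particular, $K^m\le\rho^{-\theta m/10}$ for $m\geq1$, and
$K_\delta\le\rho^{-\theta m}$ for $m>m_0$.

We write $F=F_t$, $z_j=F^j(z)$, $v_j=DF^j(z)v$ and $D_j=|v_j|$. The standard basis is
$\be_1,\be_2$. A vector is \emph{flat} if its slope is at most $\sqrt\eps$ in absolute
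value. The second row, the second column and the determinant of $DF$ are $O(\eps)$. So
$v_j$ has slope $O(\eps)$ whenever $D_{j-1}\le KD_j$.
\end{convention}

\subsection{Products of derivatives}

Given an orbit and a vector, put
\[
N(i,j)=\|DF^{j-i}(z_i)\|,\quad \Gamma(i,j)=\frac{N(i,j)D_i}{D_j},\quad
E(h,j)=\sum_{i=h}^{j-1}\frac{N(i+1,j)D_i^2}{D_j}.
\]
The sum $E$ will control second order errors. For $i\le l\le j$,
\begin{equation}\label{G1}
\Gamma(i,j)\le\Gamma(i,l)+(K\eps)^{l-i}(D_i/D_l)^2\,\Gamma(l,j).
\end{equation}
Indeed, the image under $DF^{l-i}(z_i)$ of a unit vector has component at most $N(i,l)$
along $v_l$, and at most $|\det DF^{l-i}(z_i)|D_i/D_l$ orthogonal to $v_l$. Now apply
$DF^{j-l}(z_l)$. Using \eqref{G1} one iterate at a time, we get, for $i<j$,
\begin{equation}\label{G2}
\Gamma(i,j)\le K\sum_{l=i}^{j-1}(K\eps)^{l-i}\frac{D_i^2}{D_lD_{l+1}} .
\end{equation}

\begin{lemma}\label{contr}
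On any set of pairs $(z,t)$ where $|DF^j(z)\be_1|\ge4^{-j}$ for $j\le n$, there is a
function $\phi_n$ of $C^4$ norm $O(\eps)$ with
$|DF^j(z)(\phi_n,1)|\le(K\eps)^j$ for $1\le j\le n$. If the hypothesis holds for all
$n$, then $\phi_n$ converges in $C^4$.
\end{lemma}

\begin{proof}
Put $w=DF^j\be_1$ and $\phi_j=-\langle w,DF^j\be_2\rangle/|w|^2$. The vector
$e=DF^j(\phi_j,1)$ is orthogonal to $w$, so $e=(\det DF^j)\,w^\perp/|w|^2$. Moreover
\[
\phi_{j+1}-\phi_j=-\langle DF\,w,DF\,e\rangle/|DF\,w|^2 .
\]
For $j\ge1$ this is $\det DF^j$, which has $C^4$ norm at most $(K\eps)^j$, times a
function of $C^4$ norm at most $K^j$. Also $\phi_1=O(\eps)$ in $C^4$. Summing over $j$
proves all the claims.
\end{proof}

\subsection{The neutral point}

\begin{lemma}\label{neutral}
There are $\eta>0$, depending only on $Q$, and a function $\xi=\xi_t(z)$ on
$\{|x|\le2\eta,\ |y|\le1\}$ with the following properties. It satisfies
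$|\partial_t\xi|\le K$, and $\xi_t$ tends to $x$ in $C^1$ as $s,\eps\to0$. The curve
$\{\xi=0\}$ is mapped into itself, and flat vectors along it keep their length up to a
factor $K$. If $0<d=|\xi(z)|\le\eta$ and $v$ is a flat unit vector, then, until the
orbit leaves $\{|\xi|\le\eta\}$,
\[
|\xi(z_j)|\text{ increases},\qquad \sum_j|\xi(z_j)|^3\le K,\qquad
D_j\asymp|\xi(z_j)|^3d^{-3}.
\]
The orbit leaves within $Kd^{-2}$ iterates. If $d\le\delta/2$, it stays in
$\{|\xi|<\delta\}$ for at least $d^{-2}/K$ iterates.
\end{lemma}

\begin{proof}
Use a cut-off to extend $F$ from a fixed neighborhood of $\{x=0\}$ to
$\mathbb R\times[-1,1]$, as an $O(\eps)$ perturbation of an interval map with bounded
derivatives and slope at most $-1/2$. Lemma \ref{contr} applies for all $n$. The limit
direction $(\phi_\infty,1)$ is invariant, because it is the only direction contracted
at the rate $(K\eps)^j$. Label each of its integral curves by the point $\xi$ where it
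meets $\{y=0\}$. Then $\xi\circ F=g\circ\xi$, where $g$ is $O(\eps)$-close to $Q_t$ in
$C^4$ near $0$.

At the fixed point, $d\xi$ is a left eigenvector of $DF$, so $g$ has multiplier exactly
$-1$ there. After a translation and a quadratic change of $\xi$, both close to the
identity, we have $g(\xi)=-\xi-A_t\xi^3+O(\xi^4)$ with $A_t$ close to $A$. Thus
\[
|g(\xi)/\xi|=1+A_t\xi^2+O(\xi^3),\qquad |g'(\xi)|=1+3A_t\xi^2+O(\xi^3).
\]
The first formula gives the monotonicity, the bound on the sum and the time estimates.
Comparing the two formulas and using the bound on the sum gives
$|(g^j)'(\xi)|\asymp|g^j(\xi)/\xi|^3$. Finally, flat vectors stay flat here, and
$|v|\asymp|d\xi(v)|$ for them.
\end{proof}

Define the strips $S^c=\{|x-c|<\delta\}$, $S^n=\{|\xi|<\delta\}$ and $S=S^c\cup S^n$.
The \emph{neutral order} of $z\in S^n$ is the integer $k$ with
$\rho^{k+1}<|\xi(z)|\le\rho^k$, or $\infty$ if $\xi(z)=0$. Other points have neutral
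order $0$.

\begin{lemma}\label{free}
There is $\kappa\in(0,1)$, depending only on $Q$, with the following property. Let
$z\in R_t$, let $v$ be flat, and let $n\ge0$ be the first time at which $z_n\in S$ or
$D_n\ge4D_0$. Then $n\le K_\delta$, the vectors $v_0,\dots,v_n$ are flat, and their
lengths are comparable up to a factor $K_\delta$. If $z_n\in S$, then
$D_n\ge2\kappa D_i$ for all $i\le n$.
\end{lemma}

\begin{proof}
Ma\~n\'e's theorem \cite[Chapter III]{MS} says that a compact invariant set of a $C^2$
interval map is expanding if it contains no critical point and only repelling cycles.
By Lemma \ref{oneD} and compactness, there is therefore $n_0\le K_\delta$ such that
$|(Q^{n_0})'|\ge8$ along every orbit segment in $[c_1,\beta]$ that avoids the
$\delta/2$-neighborhoods of $0$ and $c$. Since $s$ and $\eps$ are chosen after
$\delta$, the first claims follow by continuity over $n_0$ iterates.

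Suppose that $n\ge1$ and $z_n\in S$. Either $z_n$ is near $\{x=c\}$, or, because
$|\xi|$ increases near the neutral point, $z_{n-1}$ is near $\{x=x^*\}$. Apply Lemma
\ref{oneD} with $Z$ a fixed neighborhood of $\{c,x^*\}$, and use continuity again.
\end{proof}

\section{Critical points and recovery of expansion}\label{s:crit}

\subsection{Critical points of finite order}

\begin{definition}
A pair $(z,v)$ with $z\in F^m(R_t)$ and $v\neq0$ is \emph{$m$-critical} if
\begin{equation}\label{crit}
|v_{-j}|\le\kappa^{-j}|v|\quad\text{and}\quad|v_j|\le\rho^j|v|\qquad(1\le j\le m).
\end{equation}
Let $\CC_m(t)$ be the set of base points of such pairs. These sets decrease with $m$.
The \emph{order} of $(z,v)$ is the supremum of the $m$ for which it is $m$-critical. A
pair of finite order $k$ is \emph{regular} if $|v_{k+1}|>\rho^{k+1}|v|$.
\end{definition}

For $z\in\CC_m(t)$ put $w_j=DF^{j-1}(z_1)\be_1$, and let $p_m=p_m(z)$ be the first $j$
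with $|w_j|\ge\rho^{-3m/2}$. Since $\|DF\|\le K$ and $\rho$ is small, finite values
satisfy $p_m>p_{m-1}$ and $p_m\ge10m$.

We say that $t$ has property $(\mathrm P_m)$ if, for every $z\in\CC_m(t)$, the time
$p_m$ is finite and:
\begin{enumerate}[\rm(P1)]
\item $|w_j|\ge1$ and $|w_j|\ge\rho^{3\alpha m}|w_i|$ for $1\le i\le j\le p_m$;
\item the points $z_1,\dots,z_{p_m}$ have neutral order less than $\alpha m$;
\item at most $\rho^{-\alpha m/100}$ of these points lie outside $S^n$.
\end{enumerate}
For $m\ge m_1$, conditions (P2), (P3) and Lemma \ref{neutral} give
$p_m\le\rho^{-3\alpha m}$.

The next lemma shows that $\CC_m$ consists of few small clusters and controls their
motion with $t$.

\begin{lemma}\label{cluster}
Let $m\ge m_1$. Let $(z,v)$ be $m$-critical for $F_t$, with $|v|=1$ and $|w_j|\ge1$ for
$j\le m$. Let $(z',v')$ be $m$-critical for $F_{t+\tau}$, and suppose that
$|z'_{-m}-z_{-m}|+|\tau|\le3\rho^{\theta m}$. Put $r=|\tau|+\rho^m$. Then
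\[
z'-z=av+\tau y_*\be_2+O(K^mr^2),\qquad |a|\le K^mr,\quad|y_*|\le K .
\]
\end{lemma}

\begin{proof}
The vectors $v$ and $v'$ have slope $O(\eps)$. Let $X$ be the first component of
$F_{t'}^m$ near $z_{-m}$, for $t'$ near $t$. Its derivative in the unit direction of
$v_{-m}$ is at least $\kappa^m/2$ in absolute value. Let $Y$ be the affine coordinate
centered at $z_{-m}$ and orthogonal to $v_{-m}$. Then $(X,Y,t')$ are coordinates on a
box of size $K^{-m}$, which contains $(z'_{-m},t+\tau)$, and in them
\[
F_{t'}^m=(X,H(X,Y,t')),\qquad \|H\|_{C^3}\le K^m,\qquad
\|\partial_YH\|_{C^1}\le(K\eps)^m .
\]
The last bound holds because $\partial_YH$ is $\det DF^m$ divided by the Jacobian of
$(X,Y)$. Put $H_0(X,t')=H(X,0,t')$, and write $z=(x,y)$, $z'=(x',y')$. Since
$|v'_{-m}|\le\kappa^{-m}|v'|$,
\begin{equation}\label{graph}
y'=H_0(x',t+\tau)+O((K\eps)^m),\quad
\operatorname{slope}v'=\partial_XH_0(x',t+\tau)+O((K\eps)^m).
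\end{equation}

At $u=0$, the curve $u\mapsto F_t^m(z_{-m}+uv_{-m})$ has velocity $v$. The wedge
product of $v$ with its acceleration is
\[
\sum_{j=1}^m\det DF^{j-1}(z_{1-j})\;v_{1-j}\wedge D^2F(z_{-j})(v_{-j},v_{-j})=O(1).
\]
The same computation, with $\partial_tF$ in place of $D^2F$, bounds
$v\wedge\partial_tF_t^m(z_{-m})$. So $\partial_X^2H_0$ and $\partial_tH_0$ are $O(1)$
at $(x,t)$. Shrinking the box to a smaller size of the form $K^{-m}$, we may assume
that these bounds and $|\partial_XH_0|\le1$ hold on all of it. We may also assume that
$|DF^j\be_1|\ge1/2$ for $j<m$ near the image under $F$ of the graph of $H_0$. Then
$\phi=\phi_{m-1}$ of Lemma \ref{contr} is defined there.

Let $G(X,t')$ be the coefficient of $\be_1$ when the vector
$\partial_X\bigl(F_{t'}(X,H_0)\bigr)$ is written in the basis $\be_1,(\phi,1)$. Then
\[
\partial_XG=Q_{t'}''(X)+O(\eps),\qquad|\partial_{t'}G|\le K^m .
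\]
By \eqref{crit} with $j=1$, both $x$ and $x'$ are within $K\rho$ of $c$, so
$\partial_XG\ge1/K$ between them. By \eqref{crit} with $j=m$, by \eqref{graph} and by
Lemma \ref{contr}, both $G(x,t)$ and $G(x',t+\tau)$ are $O(\rho^m)$. Hence
$|x'-x|\le K^mr$. Now expand the first formula of \eqref{graph} to second order at
$(x,t)$, and put $y_*=\partial_tH_0(x,t)$.
\end{proof}

Sort the points $z\in\CC_k(t)$ by the square of side $\rho^{\theta k}$ that contains
$z_{-k}$, and apply the lemma with $\tau=0$. This shows that, if $(\mathrm P_k)$ holds
and $k\geq m_1$, then
\begin{equation}\label{small}
\text{the $x$-projection of $\CC_k(t)$ has measure at most $\rho^{0.9k}$.}
\end{equation}

\subsection{Passage through a strip}

\begin{lemma}\label{block}
Let $v$ be a flat unit vector at $z$, and let $m_1\le k<\infty$. Suppose that either
$z$ has neutral order $k$, or $(z,v)$ is regular of order $k$ and $(\mathrm P_k)$
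holds. Then there is a time $e\ge1$ such that, for $0\le i\le j\le e$,
\[
D_e\ge\rho^{-2k/5},\quad D_j\le D_e,\quad D_j\ge\rho^{2k}D_i,\quad
\Gamma(0,j)+E(0,j)\le\rho^{-2k/3}D_e .
\]
The points $z_0,\dots,z_e$ have neutral order at most $k$, and at most
$K_\delta+\rho^{-\alpha k/100}$ of them lie outside $S^n$.
\end{lemma}

\begin{proof}
In the neutral case put $d=|\xi(z)|$. Let $e$ be the first time with
$D_e\ge d^{-3}/K$, where $K$ is so large that this happens inside $\{|\xi|\le\eta\}$.
Lemma \ref{neutral} gives $D_j\ge D_i/K$, so $\Gamma\le K$ by \eqref{G2}. Then
$E(0,j)\le K\sum_{i<e}D_i\le Kd^{-3}$, and all the claims follow.

In the critical case put $p=p_k(z)$, and write $v_1$ in the basis
$\be_1,(\phi_{p-1},1)$ at $z_1$. Lemma \ref{contr} gives a number $a$ with
\[
|v_j-aw_j|\le(K\eps)^j\qquad(1\le j\le p).
\]
Taking $j=k$ gives $|a|\le2\rho^k$. Taking $j=k+1$ and using regularity gives
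$|a|\ge\rho^{k+1}K^{-k}\ge\rho^{1.01k}$. Thus
$D_p\ge|a||w_p|/2>\rho^{-2k/5}$. Let $e\le p$ be the first time with
$D_e\ge\rho^{-2k/5}$.

By (P1) and \eqref{G2} applied to the vectors $w_j$,
\[
N(i,j)\le K\rho^{-6\alpha k}|w_j|/|w_i|\qquad(1\le i\le j\le p).
\]
Therefore $D_j\ge D_p/N(j,p)\ge\rho^{7\alpha k}|a||w_j|$ for $1\le j\le p$. For
$0\le i\le j$, (P1) also gives $D_i\le2|w_j|$. Hence $D_j\ge\rho^{2k}D_i$.

For $0\le i<j\le e$, the same bounds give
\[
N(i+1,j)/D_j\le\rho^{-14\alpha k}/(|a||w_{i+1}|).
\]
For $1\le i<e$ we have $|a||w_i|\le2\rho^{-2k/5}$, and so
\[
\frac{D_i^2}{|a||w_{i+1}|}\le\frac{2|a|^2|w_i|^2+2}{|a||w_{i+1}|}
\le4\rho^{-2k/5-3\alpha k}+\frac2{|a|}\le\frac3{|a|}.
\]
The final bound also holds for $i=0$. There are at most $p\le\rho^{-3\alpha k}$ terms
in $E(0,j)$, and $\Gamma(0,j)\le KN(1,j)/D_j$. Thus
\[
\Gamma(0,j)+E(0,j)\le\rho^{-1.03k}\le\rho^{-2k/3}D_e .
\]
The last sentence of the lemma follows from (P2) and (P3).
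\end{proof}

\subsection{Steps}

We now cut an orbit with a vector into \emph{steps}. Suppose that $v_h$ is flat and
that $D_j\le2D_h$ for all earlier times $j$ under consideration. Starting at $h$,
follow the orbit up to the time $n$ given by Lemma \ref{free}. If $z_n\notin S$, the
step ends at $e=n$ and has order $0$.

If $z_n\in S$, we call $n$ an \emph{entry}. Its order, which is also the order of the
step, is the neutral order of $z_n$ if $z_n\in S^n$, and the order of $(z_n,v_n)$ if
$z_n\in S^c$. At an entry,
\begin{equation}\label{entry}
D_j\le D_n/\kappa\quad\text{for all earlier $j$ under consideration.}
\end{equation}
Suppose that there are more than $m_1$ such times $j$. Then a critical entry has order
at least $m_1$, since $|DF^j(z_n)v_n|\le K^j\delta D_n$. It is regular if its order is
less than the number of those times. A neutral entry always has order at least $m_1$.
When Lemma \ref{block} applies at the entry, the step ends at the time $e$ constructed
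in its proof.

In all cases $D_e\ge4D_h$, $D_j\le D_e$ for all earlier $j$, and $v_e$ is flat. So the
next step can start at $e$.

\begin{lemma}\label{concat}
Suppose that $[h_0,n]$ consists of steps of order at most $k$, possibly followed by the
part of one more step up to its entry $n$. Then, for $h_0\le i\le j\le n$,
\[
D_j\ge K_\delta^{-1}\rho^{2k}D_i,\qquad
D_{h_0}\Gamma(h_0,j)+E(h_0,j)\le K_\delta\rho^{-2k/3}D_n .
\]
\end{lemma}

\begin{proof}
Let $h_0<h_1<\dots$ be the division points, the last one being $n$. Lemmas \ref{free}
and \ref{block} give both inequalities within each piece. The first inequality follows
in general, because $D_i\le D_{h_u}$ for $h_0\le i\le h_u$ whenever a step ends at
$h_u$.

For the second, put $B=K_\delta\rho^{-2k/3}$ and fix $j$. Applying \eqref{G1} at the
division points gives, for $h_u<j$,
\[
D_{h_u}\Gamma(h_u,j)\le B\sum_{u'\ge u}(K\eps)^{u'-u}D_{h_{u'+1}} .
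\]
Let $[h,e]$ be a step with $e<j$. The terms of $E(h_0,j)$ with $h\le i<e$ are
$\Gamma(i+1,j)D_i^2/D_{i+1}$. By \eqref{G1} with $l=e$, their sum is at most
$E(h,e)+2D_e\Gamma(e,j)$. Summing over the steps, we bound the left side of the second
inequality by $KB\sum_uD_{h_u}$. This is at most $KBD_n$, by the geometric growth of
$D_{h_u}$ and by \eqref{entry}.
\end{proof}

\section{Exclusion of parameters}\label{s:excl}

For $z\in\CC_m(t)$ we cut the orbit of $(z_1,\be_1)$ into steps, starting at time $1$.
In this section $D_j=|w_j|$. Put $\Omega_{m_0}=I$. For $m>m_0$, call an entry
$n\le p_m(z)$ \emph{bad} if its order is at least $\alpha m$. Let $\Omega_m$ be the set
of $t\in\Omega_{m-1}$ for which no $z\in\CC_m(t)$ has a bad entry. The next proposition
shows in particular that this definition makes sense.

\begin{proposition}\label{induction}
\begin{enumerate}[\rm(i)]
\item Every $t\in I$ has $(\mathrm P_m)$ for $m_1\le m\le m_0$, and there is no entry
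up to time $p_m$.
\item Let $m>m_0$, $t\in\Omega_{m-1}$ and $z\in\CC_m(t)$. Then the steps are defined up
to a finite time $n^*>p_{m-1}$, which is the first bad entry or, if there is none,
$p_m$. Conditions {\rm(P1)--(P3)} hold up to time $n^*$, except that {\rm(P2)} and
{\rm(P3)} are not asserted at a bad entry itself.
\end{enumerate}
In particular, every $t\in\Omega_m$ has $(\mathrm P_m)$.
\end{proposition}

\begin{proof}
(i) Only a bounded number of iterates is involved, and $\eps$ is chosen last. So it
suffices to argue with $Q_t$ and its critical point $c(t)$. For $z=(x,y)\in\CC_m(t)$ we
have $|(Q_t^j)'(x)|\le2\rho^j$ for $j\le m$. In particular, $|x-c(t)|\le K\rho$. If
$|x-c(t)|\le K\rho^j$ with $j<m$, then the next $j$ iterates lie near $c_1$ or $\beta$,
where $|Q_t'|>2$. Hence $|x-c(t)|\le K\rho^{j+1}$, with the same $K$.

It follows that $Q_t(x)$ is within $K(\rho^{2m}+s)$ of $\beta_t^-$. By bounded
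distortion near $\beta_t$, the orbit remains within
$K(\rho^{2m}+s)\rho^{-3m/2}\le K\rho$ of $\{\beta_t^-,\beta_t\}$ up to time $p_m$. So
$D_{j+1}\ge2D_j$ for $j<p_m$, and $p_m\le3m\log(1/\rho)$. This gives (P1)--(P3).

(ii) We argue by induction on $m$, so $(\mathrm P_k)$ holds for $m_1\le k<m$. Consider
an entry $n\in(p_{m'-1},p_{m'}]$ with $m_0<m'\le m$. It has more than $m'$ earlier
times. Its order is less than $\alpha m'$ if $m'<m$, because $t\in\Omega_{m'}$. The
same holds for $m'=m$ unless the entry is bad. So Lemma \ref{block} applies at all
entries before the first bad one. Each step multiplies $D$ by at least $4$, so $n^*$ is
reached within $2m\log(1/\rho)$ steps.

Lemma \ref{concat} gives
$D_j\ge K_\delta^{-1}\rho^{2\alpha m}D_i\ge\rho^{3\alpha m}D_i$ for $i\le j\le n^*$.
With $i=p_{m-1}$ this gives $D_j\ge1$ for $j>p_{m-1}$, so (P1) holds. Condition (P2)
follows from the last sentence of Lemma \ref{block}. By the same sentence, the number
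of points outside $S^n$ is at most
\[
2m\log(1/\rho)\,(K_\delta+\rho^{-\alpha^2m/100})\le\rho^{-\alpha m/100}.\qedhere
\]
\end{proof}

\begin{lemma}\label{speed}
In the situation of Proposition \ref{induction}{\rm(ii)}, let $|y_*|\le K$, and put
\[
U_j=(\partial_tF_t^j)(z)+y_*DF^j(z)\be_2 .
\]
Then $|U_j-Tw_j|\le TD_j/5$ and $N(m,j)\le\rho^{-7\alpha m}D_j$ for $m\le j\le n^*$.
\end{lemma}

\begin{proof}
For $i\le n^*$, let $m(i)$ be the least $m'\ge m_1$ with $i\le p_{m'}$. Then
$m(l)\le m(i)+l-i$ for $l\ge i$. By (P1), $D_l\ge\rho^{3\alpha m(l)}D_i$. So \eqref{G2}
gives
\[
N(i,j)\le\rho^{-7\alpha m(i)}D_j/D_i\qquad(1\le i\le j\le n^*).
\]
This contains the second claim.

If $m(i)=m'>m_1$, then $D_i\ge\rho^{3\alpha m'-3(m'-1)/2}\ge\rho^{-1.4m'}$, and there
are at most $2\rho^{-3\alpha m'}$ such $i$. Put $J=p_{m_1}$, which is at most
$K_\delta$. We obtain
\[
\sum_{J<i\le j}N(i,j)\le2\rho^{m_1}D_j,\qquad N(J,j)\le K_\delta D_j .
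\]
As $m_0\to\infty$ and $\eps\to0$, the first $J$ iterates of $z$ converge to those of
$c$ under $Q$. Hence $U_J-T_Jw_J\to0$, where $T_J$ is the sum of the first $J$ terms of
\eqref{T}, and $|T_J-T|\le K2^{-J}$. The first claim now follows from
\[
U_j=DF^{j-J}(z_J)U_J+\sum_{i=J}^{j-1}DF^{j-i-1}(z_{i+1})\,\partial_tF(z_i).\qedhere
\]
\end{proof}

\begin{proposition}\label{measure}
For $m>m_0$, the outer measure of $\Omega_{m-1}\setminus\Omega_m$ is at most
$\rho^{\alpha m/10}|I|$. Hence $\Omega=\bigcap_m\Omega_m$ contains a set of positive
measure.
\end{proposition}

\begin{proof}
Put $k=\lceil\alpha m\rceil$ and $r_m=\rho^{3m/2+3k/4}$, so that $r_m<|I|$. Cover $I$
by at most $2|I|/r_m$ intervals of length $r_m$.

For each $t\in\Omega_{m-1}\setminus\Omega_m$, choose $z\in\CC_m(t)$ with a first bad
entry $n$. Give $t$ a \emph{label} consisting of:
\begin{itemize}
\item the square of a grid of side $\rho^{\theta m}$ that contains $z_{-m}$;
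\item the type of the entry, neutral or critical;
\item for a critical entry, the square of a grid of side $\rho^{\theta k}$ that
contains $z_{n-k}$.
\end{itemize}
There are at most $\rho^{-0.03k}$ labels. Fix a label and one interval of the cover.

\emph{Comparison of two orbits.}
Let $t$ and $t+\tau$ be parameters in this interval with this label. Let their data be
$(z,n)$ and $(z',n')$, with $n'\le n$. Put $\Delta_j=z'_j-z_j$ and
$\lambda=|\tau|+\rho^{1.8m}\le2r_m$. By Lemma \ref{cluster},
$|\Delta_j|\le K^m\rho^m$ for $j\le m$. The critical vector at $z$ is contracted by
$\rho^m$ in $m$ iterates, so the same lemma and Taylor's formula give
\[
|\Delta_m-\tau U_m|\le K^m\rho^{2m}\le\rho^{1.9m}.
\]
We claim that
\begin{equation}\label{compare}
|\Delta_j-\tau Tw_j|\le T\lambda D_j/3\qquad(m\le j\le n).
\end{equation}
Assume this for the times in $[m,j)$. At those times $|\Delta_i|+|\tau|\le K\lambda
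D_i$. Propagating the error at time $m$ and the later second order errors, we get
\[
|\Delta_j-\tau U_j|\le\rho^{1.9m}N(m,j)+K\lambda^2E(1,j)D_j .
\]
Since $D_n\le K\rho^{-3m/2}$, Lemma \ref{concat} gives
$\lambda E(1,j)\le K_\delta\rho^{k/12}$. So the right side is at most
$T\lambda D_j/10$, and Lemma \ref{speed} proves \eqref{compare}. In particular,
$|\Delta_j|\le K\rho^{3k/4}$ for all $j\le n$.

\emph{The number of entry times.}
If the entry $n'$ is critical, then $z'_{n'}\in S^c$. If it is neutral, then
$z'_{n'-1}$ has smaller neutral order than $z'_{n'}$, so it lies outside
$\{|\xi|\le\eta\}$. In either case one of $z_{n'}$ and $z_{n'-1}$ lies outside $S^n$.
The entry times are bounded by $2\rho^{-3\alpha m}$, so we may take for $t$ a parameter
with the largest $n$. Then (P3) shows that $n'$ takes at most $3\rho^{-0.01k}$ values.

\emph{Parameters with the same entry time.}
Now let $t$ and $t+\tau$ be any two of these parameters with $n'=n$. In the critical
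case, Lemma \ref{cluster} with $k$ in place of $m$ gives
$|\Delta_n|\le\rho^{0.98k}$. In the neutral case,
$|\xi_t(z'_n)-\xi_t(z_n)|\le2\rho^k+K|\tau|$. The vector $w_n$ is flat and $\xi_t$ is
$C^1$-close to $x$. So in both cases \eqref{compare} gives
\[
|\tau|D_n\le K(\rho^{0.98k}+\rho^{1.8m}D_n).
\]
By \eqref{entry}, $D_n\ge\kappa\rho^{-3(m-1)/2}$. Hence
$|\tau|\le\rho^{3m/2+0.97k}=\rho^{0.22k}r_m$.

Summing over entry times, labels and intervals bounds the outer measure by
$6\rho^{0.18k}|I|\le\rho^{\alpha m/10}|I|$. For large $m_0$ the sum of these bounds
over $m>m_0$ is less than $|I|/2$.
\end{proof}

\section{The attractor}\label{s:att}

Fix $t\in\Omega$ and put $\Lambda=\bigcap_{n\ge0}F^n(R_t)$. Let $\Pi$ be the saddle
orbit of $F$ that continues the orbit of period two of $Q|[c_1,\beta]$.

\subsection{Growth of unstable arcs}

Call a $C^1$ arc $W\subset\Lambda$ \emph{admissible} if $|v_{-j}|\le2|v|$ for all
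$j\ge0$ and all vectors $v$ tangent to $W$. Its tangent vectors are flat. Its unit
tangent is $K$-Lipschitz. Indeed, for unit tangents $v,v'$ at distance $u$ along $W$,
\[
|v_{1-j}\wedge v'_{1-j}|\le K\eps\,|v_{-j}\wedge v'_{-j}|+Ku\qquad(j\ge1).
\]

Let $W\subset\Lambda$ be an arc on which $|v_{-j}|/|v|\to0$ uniformly, and let
$z\in W$. Choose $j_0\geq0$ that maximizes $|v_{-j}|$ at $z$. By continuity, all short
arcs of $F^{-j_0}(W)$ around $z_{-j_0}$ are admissible. This remark applies to arcs of
$W^u(\Pi)$ and to Pesin local unstable manifolds.

\begin{lemma}\label{growth}
There is $\ell_0\ge1/K_\delta$ such that every admissible arc $W$ of length
$\ell<\ell_0$ has an iterate containing an admissible arc of length at least $2\ell$.
\end{lemma}

\begin{proof}
Define $k$ by $\rho^{k+1}<\ell^{5/4}\le\rho^k$. For small $\ell_0$ we have $k\ge m_1$.
Consider the first step of each point of $W$, with its tangent vector. If one of these
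steps has its entry at time $n\le K_\delta$, then $F^n$ maps $W$ onto a flat graph and
contracts it by at most a factor $K_\delta$. By \eqref{small}, the points whose first
step has order at least $k$ therefore have total length at most
$K_\delta\rho^{0.9k}<\ell/3$.

So we can choose $z$ in the middle third of $W$ whose first step $[0,e]$ has order less
than $k$. Parametrize $W$ by arc length as $\zeta(u)$, with $\zeta(0)=z$ and
$\zeta'(0)=v$. Put $\zeta_j=F^j\circ\zeta$. Suppose that $|\zeta_i'-v_i|\le D_i/10$ on
$[-u_1,u_1]$ for all $i<j$. Then $|\zeta_i-z_i|\le2u_1D_i$, and the chain rule gives
\[
|\zeta_j'-v_j|\le Ku_1\bigl(\Gamma(0,j)+E(0,j)\bigr)D_j .
\]
By Lemma \ref{concat}, the bound $D_j/10$ thus persists for all $j\le e$ if
\[
u_1=\min\{\ell/3,\ \rho^{2k/3}/(K_\delta D_e)\}.
\]
Since $D_e\ge4$ and $D_j\le D_e$, the arc $\zeta_e([-u_1,u_1])$ is admissible. Its
length is at least $1.8u_1D_e\ge\min\{2\ell,\ell^{5/6}/K_\delta\}=2\ell$.
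\end{proof}

\begin{lemma}\label{cross}
Every admissible arc intersects $W^s(\Pi)$ transversely. For every $j_0$, it also
contains a point $z$ such that, for some $j\ge j_0$, the point $z_j$ is near
$\{x=x^*\}$ and $\xi(z_{j+1})=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{growth}, some iterate of the arc contains a flat graph of length
$\ell_0$. Starting from a very short subarc, we can make this iterate as late as we
wish.

By Lemma \ref{oneD}, the $Q$-preimages of $x^*$ are dense in $[c_1,\beta]$, and so are
those of the orbit of period two. Their orbits avoid $c$. Choose a finite
$\ell_0/10$-dense set of each kind. The curves $\{\xi=0\}$ and
$W^s_{\rm loc}(\Pi)$ are nearly vertical graphs over $[-1,1]$. Since $s$ and $\eps$ are
chosen after $\ell_0$, the corresponding transverse crossings persist for every flat
graph of length $\ell_0$ in $R_t$.
\end{proof}

\subsection{Absence of SRB measures}

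\begin{proposition}\label{noSRB}
No SRB measure of $F$ is supported in $R_t$.
\end{proposition}

\begin{proof}
Suppose that $\mu$ is one. It is supported in $\Lambda$. For $z\notin S^n$, let
$\Psi(z)$ be the number of consecutive iterates $z_1,z_2,\dots$ that lie in $S^n$. Put
$\Psi=0$ on $S^n$. The sets $F^n\{\Psi\ge n\}$, $n\ge1$, are disjoint. Hence
$\int\Psi\circ F^j\,d\mu\le1$ for every $j\ge0$.

Take a measurable partition subordinate to the unstable manifolds. On almost every
element, all the functions $\Psi\circ F^j$ are integrable for the conditional measure.
Almost every element contains an arc $W$ of a local unstable manifold, and the
conditional density is positive and continuous on it \cite[Corollary 6.1.4]{LY}. So all
the functions $\Psi\circ F^j$ are integrable for arc length on some such compact arc
$W$.

We have $W\subset\Lambda$, because the backward orbits of its points approach
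$\Lambda\subset\operatorname{Int}R_t$. A backward iterate of $W$ contains an admissible
arc. So Lemma \ref{cross} gives $z\in W$ and $j\ge0$ with $z_j$ near $\{x=x^*\}$ and
$\xi(z_{j+1})=0$. For $z'\in W$ near $z$ we have
$|\xi(z'_{j+1})|\le K^{j+1}|z'-z|$. By Lemma \ref{neutral}, $\Psi(z'_j)$ is at least a
positive constant times $|z'-z|^{-2}$. This is not integrable on $W$, a contradiction.
\end{proof}

\subsection{Transitivity}

\begin{proposition}\label{maximal}
$\Lambda$ is the closure of $W^u(\Pi)$.
\end{proposition}

\begin{proof}
Clearly $W^u(\Pi)\subset\Lambda$. Let $z\in\Lambda$ and let $n$ be large. We first find
a long segment of $z_{-n},\dots,z_0$ along which a vector is not strongly contracted.
Then we shadow this segment by a point of $W^u(\Pi)$.

Start cutting the orbit of $(z_{-n},\be_1)$ into steps. \emph{Interrupt} the process at
a critical entry that occurs $l$ iterates after the start if $l\le m_1$ or if its order
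is at least $l$. Then start again at the next point with the vector $\be_1$. Call the
resulting segments \emph{runs}. A neutral entry of infinite order makes the current run
infinite. Within a run, Lemma \ref{block} applies at all other entries. Critical
entries have order less than the elapsed time, and neutral passages contract by at most
a factor $K$. So after $l$ iterates of a run the vector has length at least
$\kappa_1^l$, where $\kappa_1=\rho^2/K_\delta$.

Suppose that a run is interrupted after $l$ iterates. If $l>m_1$, its last point
belongs to $\CC_l(t)$. By Section \ref{s:excl}, the next run then lasts at least
$p_l-1\ge2l+2$ iterates. If $l\le m_1$, its last point is in $S^c$, so the next
$2m_1+3$ points are near $\{x=c_1\}$ or $\{x=\beta\}$, and the next run again lasts at
least $2l+2$ iterates. Thus the lengths of the runs at least double. One of the last
two runs that meet $[-n,0]$ therefore has at least $n/4$ iterates in that interval.

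Fix a small $\eta_1>0$ depending only on $Q$. By Lemma \ref{oneD} and continuity,
$W^u(\Pi)$ contains an arc $W$ whose $x$-projection covers
$[c_1+\eta_1,\beta-\eta_1]$. This arc lies in $\{|y|\le\eps\}$. Every orbit in $R_t$
reaches the strip over $[c_1+2\eta_1,\beta-2\eta_1]$ within a time bounded in terms of
$s$. Discard this initial part of the long run. We obtain a point $z_i$ in that strip,
an integer $L\ge n/5$ with $-n\le i\le i+L\le0$, and a unit vector $v$ at $z_i$ of
slope $O(\eps)$, such that
\[
|DF^l(z_i)v|\ge C^{-l}\qquad(0\le l\le L).
\]
Here and below $C$ may depend on $s$, but not on $\eps$ or $n$.

Write the displacement of a nearby orbit at time $i+l$ as $\Delta_l=(X_l,Y_l)$, in the
orthonormal frame whose first vector is parallel to $DF^l(z_i)v$. In these frames $DF$
is upper triangular. Prescribe $X_L=0$ and $|Y_0|\le\eps^{3/4}$. Solve the orbit
equation for $Y$ forwards, and then for $X$ backwards. This gives a fixed point
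equation whose right sides satisfy
\[
|Y_l|\le(C\eps)^l|Y_0|+C^l\sum_{j<l}(C\eps)^{l-j-1}|\Delta_j|^2,\qquad
|X_l|\le\sum_{j\ge l}C^{j+1}\bigl(|Y_j|+|\Delta_j|^2\bigr),
\]
with the corresponding Lipschitz bounds. Fix $\omega\le\min\{C^{-3},K^{-6}\}$. For
small $\eps$, the equation defines a contraction of the ball
$\{\max_l\omega^{-l}|\Delta_l|\le\sqrt\eps\}$.

As $Y_0$ varies, the initial point of the solution describes a continuous curve within
$\sqrt\eps$ of $z_i$. The curve passes from $\{y<-\eps\}$ to $\{y>\eps\}$, so it meets
$W$. Hence $z_{i+L}$ is within $\omega^{n/5}$ of $W^u(\Pi)$, and $z$ is within
$K^n\omega^{n/5}$ of $W^u(\Pi)$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pert}]
By Proposition \ref{measure} it suffices to treat $t\in\Omega$. Assertion (ii) holds
because the neutral fixed point lies in $R_t$, and (iii) is Proposition \ref{noSRB}. By
Lemma \ref{cross}, transverse homoclinic points are dense in $W^u(\Pi)$. By Proposition
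\ref{maximal}, $\Lambda$ is then the homoclinic class of $\Pi$.

It remains to find a dense orbit with exponential growth. Let $3\chi$ be the positive
Lyapunov exponent of $\Pi$. Take a sequence $q_1,q_2,\dots$ of transverse homoclinic
points that accumulates on every point of $\Lambda$. We construct nested compact arcs
$W_i\subset W^u(\Pi)$ and times $n_i$. The arc $F^{n_i}(W_i)$ will be $C^1$-close to a
local unstable manifold of a point of $\Pi$ and will cross its local stable manifold.
Tangent vectors of $W_i$ will be expanded by at least $e^{\chi n_i}$ at time $n_i$.

Given $W_i$, the inclination lemma provides, for arbitrarily large $l$, a subarc that
next spends $l$ iterates near $\Pi$, then passes within $1/i$ of $q_i$, and then
returns to such a position. The duration of the excursion is bounded independently of
$l$. During the $l$ iterates near $\Pi$, tangent vectors grow at a rate of at least
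$2\chi$, up to a fixed factor. So for large $l$ the bound $e^{\chi n}$ holds throughout
the excursion, and it holds up to a fixed factor before it. This defines $W_{i+1}$.

A point of $\bigcap_iW_i$ has a dense forward orbit in $\Lambda$, and its tangent
vector satisfies $\liminf\frac1n\log D_n\ge\chi$. Start the orbit at a time that
minimizes $D_ne^{-\chi n/2}$. Then $D_n\ge e^{\chi n/2}D_0$ for all $n\ge0$.
\end{proof}

\section{Renormalization near two tangencies}\label{s:ren}

For $(a,b)$ near $(-2,0)$, let $p_{a,b}$ be the fixed point of $f_{a,b}$ near
$(-1,-1)$. Its eigenvalues are $\sigma\approx-2$ and $\lambda=b/\sigma$. For $b\ne0$
put
\[
\vartheta=-\log|\lambda|/\log|\sigma|=1-\log|b|/\log|\sigma| .
\]
We say that two quadratic homoclinic tangencies \emph{unfold independently} if their
splitting functions are local coordinates on the parameter plane.

\begin{proposition}\label{two}
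Every neighborhood of $(-2,0)$ contains a sequence of parameters, converging to a point
with $b\ne0$, at each of which $p_{a,b}$ has two quadratic homoclinic tangencies that
unfold independently. The values of $\vartheta$ along the sequence are distinct and
greater than $3$.
\end{proposition}

\begin{proof}
Let $g(x)=x^2-2$, with inverse branches $g_\pm(x)=\pm\sqrt{x+2}$. Let $\Sigma$ be the
set of $\omega\in[-2,2]$ with $|g^i(\omega)|\ge0.51$ for all $i\ge0$. Orbits of
$f_{a,b}$ correspond to solutions of
\[
x_{i+1}+bx_{i-1}=x_i^2+a .
\]
For $\omega\in\Sigma$, the operator
$(\xi_i)\mapsto(2g^i(\omega)\xi_i-\xi_{i+1})$ on $\ell^\infty$ has an inverse that is
bounded uniformly in $\omega$. By the implicit function theorem, for $|y|<3$ and
$(a,b)$ near $(-2,0)$ there is a unique solution $(x_i)_{i\ge0}$ with $x_{-1}=y$ that
stays close to $(g^i(\omega))_{i\geq0}$. Write $x_0=\psi_\omega(y,a,b)$.

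The functions $\psi_\omega$ are holomorphic on a complex domain independent of
$\omega$. By uniqueness and Montel's theorem, they depend continuously on $\omega$,
with all their derivatives. Since $g$ is expansive on $\Sigma$, the graphs
$x=\psi_\omega(y)$ are pairwise disjoint. If $\omega$ is a preimage of $-1$, the graph
lies in $W^s(p_{a,b})$. The points
\[
\omega_j=g_-g_+^j(-1),\qquad\omega_{j,l}=g_-g_+^jg_-^lg_+(-1)\qquad(j,l\ge1)
\]
are such preimages. They belong to $\Sigma$, since $|g_-^l(1)|\ge\sqrt{2-\sqrt3}>0.51$.
We have $\omega_j\to-2$. For fixed $j$, the points $\omega_{j,l}$ are distinct and
converge to $\omega_j$.

The backward $g$-orbits $0,\pm\sqrt2,g_-(\pm\sqrt2),g_-^2(\pm\sqrt2),\dots$ converge to
$-1$ and do not return to $0$. Local unstable manifolds depend analytically on the
parameters, also across $b=0$. So $W^u(p_{a,b})$ contains two graphs
$y=h_\pm(x,a,b)$ over a neighborhood of $x=0$, with $h_\pm(0,-2,0)=\pm\sqrt2$. Their
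images meet the graph of $\psi_\omega$ at the zeros of
\[
x\longmapsto x^2+a-bh_\pm(x,a,b)-\psi_\omega(x,a,b).
\]
This function has a non-degenerate minimum near $0$. Its value $\mu_{\pm,\omega}(a,b)$
is the splitting function.

For $\omega=-2$ and $b=0$ we have $\psi_\omega=-(1+\sqrt{1-4a})/2$. So, at $(-2,0)$,
\[
\mu_{\pm,-2}=0,\qquad\partial_a\mu_{\pm,-2}=2/3,\qquad
\partial_b(\mu_{+,-2}-\mu_{-,-2})=-2\sqrt2 .
\]
Hence, for $\omega,\omega'\in\Sigma$ near $-2$, the map
$(\mu_{+,\omega},\mu_{-,\omega'})$ has a unique zero near $(-2,0)$. This zero is
non-degenerate and depends continuously on $(\omega,\omega')$. Because the graphs are
disjoint, it has $b\ne0$ when $\omega\ne\omega'$, and different $\omega'$ give
different zeros.

Fix a large $j$, and take $\omega=\omega_{j+1}$ and $\omega'=\omega_{j,l}$ with
$l\to\infty$. The zeros converge to the zero for $\omega'=\omega_j$, which has small
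$b\ne0$. They all lie on the curve $\mu_{+,\omega}=0$, a graph $a=a(b)$ of bounded
slope. Along it,
$d\vartheta/db=-1/(b\log|\sigma|)+O(|\log|b||)\ne0$. This completes the proof.
\end{proof}

\begin{proposition}\label{renorm}
Given a neighborhood $V$ of $(-2,0)$ and $\eps'>0$, there is $\gamma$ with
$|\gamma-\gamma_*|<\eps'$ for which the following holds. There is a sequence of
iterates $f_{a,b}^M$, together with reparametrizations
$\nu\mapsto(a,b)\in V\setminus\{b=0\}$ and parameter-dependent charts, in which these
iterates converge to $(x,y)\mapsto(P_{\nu,\gamma}(x),0)$. The convergence is $C^7$ on
compact sets of $(\nu,x,y)$.
\end{proposition}

\begin{proof}
Far along the sequence of Proposition \ref{two}, $\vartheta$ is irrational or has an
arbitrarily large denominator. Thus there are no resonances up to any prescribed order.
We use Sternberg's theorem with parameters \cite{St,T}: a saddle with no resonances up
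to a certain order, which is locally bounded as a function of the eigenvalues, has
linearizing coordinates that are $C^{12}$ jointly in the point and the parameter. Fix a
parameter far along the sequence. Near it we may then write
$f_{a,b}(X,Y)=(\sigma X,\lambda Y)$ in a neighborhood of $p_{a,b}$.

Along the two tangent orbits, suitable iterates of $f_{a,b}$ have the form
\[
G_i(X_i+X,Y)=\bigl(\mu_i+A_iX^2+B_iY+O(|X|^3+|XY|+Y^2),\;Y_i+C_iX+O(X^2+|Y|)\bigr)
\]
for $i=1,2$, with $A_iB_iC_i\ne0$. Here $X_i$ is the critical point of the first
component on $\{Y=0\}$. The pair $\mu=(\mu_1,\mu_2)$ is a coordinate on the parameter
plane, and all coefficients depend on it. In this proof, constants may depend on the
chosen parameter.

Put $\sigma_i=\sigma^{n_i}$ and $\lambda_i=\lambda^{n_i}$. Choose $n_1,n_2\to\infty$
such that, at $\mu=0$,
\[
B_2C_1\lambda_1\sigma_2\longrightarrow\gamma\neq0,\qquad|\gamma-\gamma_*|<\eps'.
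\]
This is possible for the following reason. Take $n_1$ even. Since $\sigma<0$, the
parity of $n_2$ determines the sign. The limit values of $n_2-\vartheta n_1$ with these
parities fill $\mathbb R$ if $\vartheta$ is irrational. Otherwise they form a
progression whose spacing is at most twice the reciprocal of the denominator of
$\vartheta$. Note that $n_2=\vartheta n_1+O(1)$.

Define
\[
r=(A_1^2A_2\sigma_1^2\sigma_2)^{-1/3},\qquad r'=A_1\sigma_1r^2,
\]
and introduce $\nu$ by
\[
\mu_1=\frac{X_2+r'\nu_1}{\sigma_1},\qquad
\mu_2=-B_2\lambda_1Y_1+\frac{X_1+r\nu_2}{\sigma_2}.
\]
For bounded $\nu$ and $|\mu|\le n_2^{-2}$, the right sides and their derivatives are
exponentially small in $n_1$. So these equations define $\mu(\nu)$, which is
exponentially small in $C^7$. It is an embedding, because the equations also express
$\nu$ in terms of $\mu$. As functions of $\nu$, each of $\sigma_i,\lambda_i,r,r'$
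equals its value at $\mu=0$ times a factor that tends to $1$ in $C^7$.

Use the chart $(x,y)\mapsto(X_1+rx,r^3y)$. The map $f_{a,b}^{n_1}\circ G_1$ sends this
point to
\[
\bigl(X_2+r'x',\ \lambda_1(Y_1+C_1rx+O(r^2))\bigr),\qquad x'=x^2+\nu_1+O(r).
\]
Now apply $f_{a,b}^{n_2}\circ G_2$ and use $A_2\sigma_2r'^2=r$. In the chart, the image
is $(\bar x,\bar y)$, where
\[
\bar x=x'^2+\nu_2+B_2C_1\lambda_1\sigma_2\,x+O(|r|+|r'|+|\lambda_1/r'|),\qquad
\bar y=O(\lambda_2/r^3).
\]
We have $r,r'\to0$ and $|\lambda_1/r'|\asymp|\sigma_1/\sigma_2|^{1/3}\to0$. Also
$|\lambda_2/r^3|=O(|\sigma_2|^{3-\vartheta})\to0$. The Taylor remainders of $G_i$ are
sums of the indicated monomials times $C^7$ functions. So the same bounds hold for the
derivatives of order at most $7$ in $(\nu,x,y)$. The limit is \eqref{quartic}.
\end{proof}

\section{Proof of Theorem \ref{A} and Corollary \ref{B}}

\begin{proof}[Proof of Theorem \ref{A}]
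Consider the multiplier of the fixed point of $P_{\nu,\gamma_*}$ near $u_0$, as a
function of $\nu$. At $\nu(0)$ the second derivative of $P_{\nu,\gamma_*}$ vanishes at
$u_0$. So the derivative of this multiplier with respect to $\nu_1$ is $4u_0\ne0$.

Take $s$ and $\eps$ from Theorem \ref{pert}, with $s$ small. By the implicit function
theorem, every family that is sufficiently $C^7$-close to $(P_{\nu,\gamma_*}(x),0)$ has
a curve
\[
t\longmapsto(\tilde\nu_1(t),\nu_2(t)),\qquad t\in[s,2s],
\]
along which the fixed point near $(u_0,0)$ has an eigenvalue $-1$. This curve is
$C^6$-close to $\nu(t)$, and it is embedded because $\nu_2'(0)=2$. After translating
$x$ by $u_0+t$, the maps along the curve are $\eps$-close to $(Q_t(x),0)$ in $C^6$.

Proposition \ref{renorm} provides such a family consisting of rescaled iterates
$f_{a,b}^M$, with $(a,b)$ in any given neighborhood of $(-2,0)$ and $b\ne0$. These maps
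are embeddings, so Theorem \ref{pert} applies. Its conclusions are preserved by the
charts. The reparametrization carries the curve to a $C^1$ arc, and a set of $t$ of
positive measure to a subset of positive length.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The entropy is positive because $\Lambda$ contains a transverse homoclinic orbit.
Burguet \cite{Bu} proved that, for a $C^\infty$ diffeomorphism of a compact surface,
Lebesgue almost every point with $\limsup_n\frac1n\log\|DF^n(z)\|>0$ lies in the basin
of an ergodic SRB measure. Extend $F$ from a large round disc containing $R$ to a
$C^\infty$ diffeomorphism of the sphere. If such points formed a subset of $R$ of
positive measure, then some SRB measure would have a point of $R$ in its basin. It
would be supported in $R$, contrary to Theorem \ref{A}(iii).
\end{proof}

\end{document}
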